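\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\V{\mathcal{V}}
\def\K{\mathcal{K}}
\def\A{\mathcal{A}}
\DeclareMathOperator{\strop}{strop}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\sLog}{sLog}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}

\begin{document}

\title{Exact asymptotics of spherical functions and spherical amoebae}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G/H$ be a quasi-affine spherical homogeneous space. Batyrev, Harada, Hofscheier and Kaveh found the exponent with which a spherical function $\phi_\lambda$ grows along a curve, and deduced that the valuation cone lies in the limit of the spherical amoebae of $G/H$. In the first part of this paper we determine the leading coefficient. It is governed by a \textbf{$c$-function}, for which we prove a closed product formula whenever $H$ is reductive. This extends the Gindikin--Karpelevich formula from symmetric spaces to all affine spherical homogeneous spaces. An example shows that reductivity cannot be dropped. In the second part we replace the curve by a family of subvarieties of any dimension. We describe its spherical amoeba up to an error $O(t^\varepsilon)$ by means of amoebae in the \textbf{satellites} of $G/H$, and we find the exact asymptotics of its Hausdorff distance to the spherical tropicalization.
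\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $\gamma(t)=(a_1t^{v_1}+\cdots,\ \ldots,\ a_nt^{v_n}+\cdots)$ be a curve in the torus $(\C^*)^n$. Its image under the logarithm map with base $t$ is
$$\Log_t(\gamma(t))=v+\Log_t(a)+O(t^\varepsilon).$$
The first term is the tropicalization of $\gamma$. The second has size $1/|\log t|$ and records the leading coefficients. This paper is about the second term when the torus is replaced by a spherical homogeneous space. There a new ingredient appears, because the analogues of the functions $|x^\lambda|^2$ are not multiplicative in $\lambda$.

Let $G$ be a connected complex reductive group, $K$ a maximal compact subgroup, and $X=G/H$ a quasi-affine spherical homogeneous space. Write $\C[X]=\bigoplus_{\lambda\in\Lambda^+}V_\lambda$, and let $\Lambda$ be the lattice generated by $\Lambda^+$. Akhiezer's \textbf{spherical function} $\phi_\lambda$ is the sum $\sum_i|f_i|^2$ over an orthonormal basis of $V_\lambda$, where the $K$-invariant Hermitian product is scaled so that $\phi_\lambda(eH)=1$. For generators $\Gamma=\{\lambda_1,\dots,\lambda_s\}$ of $\Lambda^+$, Batyrev, Harada, Hofscheier and Kaveh \cite{BHHK} introduced the \textbf{spherical logarithm} $\sLog_{\Gamma,t}=(\log_t\phi_{\lambda_i})_i$. A convergent Laurent curve $\gamma$ in $X$ determines a point $v=v_\gamma$ of the valuation cone $\V$, and they proved \cite[Theorem 3.1]{BHHK} that
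\begin{equation}\label{eq:BHHK}
\phi_\lambda(\gamma(t))=t^{2v(\lambda)+o(1)}\qquad(t\to0).
\end{equation}
They deduced that the limit of $\sLog_{\Gamma,t}(X)$ contains $\V$. They also showed \cite[Theorem 2]{BHHK} that $\phi_\lambda\phi_\mu/\phi_{\lambda+\mu}$ is bounded below by some positive constant.

To sharpen these statements, choose highest weight vectors $f_\lambda\in V_\lambda$ with $f_{\lambda+\mu}=f_\lambda f_\mu$. Define $\Phi_\lambda$ in the same way as $\phi_\lambda$, but with the Hermitian product for which $\|f_\lambda\|=1$. The \textbf{$c$-function} of $X$ is given by
$$\phi_\lambda=c(\lambda)\,\Phi_\lambda .$$
Changing the $f_\lambda$ multiplies $c$ by an arbitrary homomorphism $\Lambda\to\R_{>0}$. Each rational $v\in\V$ defines a degeneration $X_v=G/H_v$ of $X$, called a satellite, and $X_v$ carries corresponding functions $\Phi_\lambda^v$. A curve with $v_\gamma=v$ has a leading coefficient $\ini(\gamma)\in X_v$ (see Section~\ref{sec:prelim}). Our starting point is the following elementary refinement of \eqref{eq:BHHK}.

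\begin{THM}\label{A}
Let $\gamma$ be a convergent Puiseux curve in $X$ and let $v=v_\gamma$. There is $\varepsilon>0$ such that, for each $\lambda\in\Lambda^+$,
$$\phi_\lambda(\gamma(t))=c(\lambda)\,\Phi^v_\lambda(\ini\gamma)\,t^{2v(\lambda)}\,(1+O(t^\varepsilon)).$$
If $v$ is in the interior of $\V$, then $\lambda\mapsto\Phi^v_\lambda(\ini\gamma)$ is multiplicative. Moreover,
$$\inf_{X}\ \frac{\phi_\lambda\phi_\mu}{\phi_{\lambda+\mu}}=\frac{c(\lambda)c(\mu)}{c(\lambda+\mu)}.$$
\end{THM}

The real problem is thus to compute $c$. Our main result does so for every reductive $H$, that is, for every affine $X$. We need the following notation.

Let $\Delta\subset\Lambda$ be Knop's root system of $X$, with positive roots $\Delta^+$ and Weyl group $W$ (Theorem~\ref{th:Knop}). Let $\rho$ be the orthogonal projection to $\Lambda_\R$ of the half-sum $\rho_G$ of the positive roots of $G$. A \textbf{facet normal} is a primitive integral linear form $\delta$ on $\Lambda$ that is nonnegative on the cone $C=\R_{\ge0}\Lambda^+$ and vanishes on one of its facets. Let $\Theta$ be the set of $W$-translates of facet normals, and let $\Theta^+$ consist of those that are nonnegative on $C$. Put
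$$k_\theta=\delta(\rho)\qquad\text{for }\theta\in W\delta .$$
We will see that this is well defined. Finally, let $\Theta_2^+$ be the set of $\theta\in\Theta^+$ such that $2\theta$ is a coroot of $\Delta$. For such $\theta$ put
$$k'_\theta=\tfrac12(n_\theta+1)-k_\theta,$$
where $n_\theta$ is the number of positive coroots of $G$ whose restriction to $\Lambda$ is a nonzero multiple of $\theta$. We write $(y)_n=y(y+1)\cdots(y+n-1)$.

\begin{THM}\label{B}
Suppose that $H$ is reductive, and choose $K$ so that $K\cap H$ is a maximal compact subgroup of $H$. Then, for a suitable choice of the $f_\lambda$ and all $\lambda\in\Lambda^+$,
\begin{equation}\label{eq:main}
c(\lambda)=\frac{\displaystyle\prod_{\beta\in\Delta^+}\big(\beta^\vee(\rho)\big)_{\beta^\vee(\lambda)}}
{\displaystyle\prod_{\theta\in\Theta^+}\big(\theta(\rho)+k_\theta\big)_{\theta(\lambda)}\ \prod_{\theta\in\Theta_2^+}\big(\theta(\rho)+k'_\theta\big)_{\theta(\lambda)}}.
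\end{equation}
\end{THM}

The condition on $K$ only fixes the base point at which the $\phi_\lambda$ are normalized. The condition on $H$ cannot be removed: in Section~\ref{sec:nonred} we give a quasi-affine $X$ for which no formula of this shape holds at any base point. Together, Theorems~\ref{A} and~\ref{B} turn \eqref{eq:BHHK} into an asymptotic equality with an explicit constant, and they give the best constant in the inequality $\phi_\lambda\phi_\mu\geq \mathrm{const}\cdot\phi_{\lambda+\mu}$.

We now pass from curves to subvarieties. Let $\K$ be the field of convergent Puiseux series. Let $Y\subset X_\K$ be a nonempty closed subvariety of pure dimension, and let $Y_t\subset X$ be its fibre at a small $t>0$. A curve is the case where $Y$ is a point. A fixed subvariety of $X$ is the case where $Y$ is defined over $\C$. The \textbf{spherical tropicalization} $\strop(Y)$ of \cite{TV} is the closure of $\{v_\gamma:\gamma\in Y(\K)\}$. As in \cite{BHHK}, we view it in $\R^s$ through $v\mapsto(v(\lambda_i))_i$. For rational $v\in\V$, the \textbf{initial degeneration}
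$$\ini_vY=\{\ini(\gamma):\gamma\in Y(\K),\ v_\gamma=v\}$$
is a Zariski closed subset of $X_v$. We write $\A_t(Z)=\sLog_{\Gamma,t}(Z)$ for the spherical amoeba of $Z$; on $X_v$ the logarithm is formed with the functions $c(\lambda_i)\Phi^v_{\lambda_i}$. The Hausdorff distance $d_H$ is taken on all of $\R^s$, with the maximum norm.

\begin{THM}\label{C}
Let $X$ be any quasi-affine spherical homogeneous space, and let $Y$ be as above. There is $\varepsilon>0$ such that the following hold as $t\to0$.
\begin{enumerate}
\item For each rational $v\in\V$, the sets $|\log t|\,(\A_t(Y_t)-2v)$ converge to $\A_{1/e}(\ini_vY)$ in the sense of Kuratowski.
\item There are rational points $v_1,\dots,v_m\in\strop(Y)$ and finite unions of open polyhedra $U_1,\dots,U_m\subset\R^s$, all independent of $t$, such that
$$d_H\Big(\A_t(Y_t),\ \bigcup_j\,U_j\cap\big(2v_j+\A_t(\ini_{v_j}Y)\big)\Big)=O(t^\varepsilon).$$
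\item We have
$$d_H\big(\A_t(Y_t),\,2\strop(Y)\big)=\frac{h(Y)}{|\log t|}+O(t^\varepsilon),\qquad
h(Y)=\max_v\,d_H\big(\A_{1/e}(\ini_vY),\,\strop(\ini_vY)\big)<\infty,$$
where $v$ runs over the rational points of $\strop(Y)$.
\end{enumerate}
\end{THM}

If $Y$ is defined over $\C$, then $\strop(Y)$ is a cone. So the convergence asked for in \cite[Question 3.4 and Conjecture 3]{BHHK} is the qualitative part of (3). The purpose of Theorem~\ref{C} is to identify what remains once the tropical limit has been subtracted.

Let us place these results in context. For symmetric spaces, $c$ is Harish-Chandra's $c$-function at the highest weights, and \eqref{eq:main} is the formula of Gindikin and Karpelevich \cite{GK}. Its relation to products of spherical functions and to Weyl's dimension formula is due to Vretare \cite{Vr}. Gindikin and Goodman \cite{GG} treated the dimension formula, case by case, for a class of non-symmetric spherical spaces. Over $p$-adic fields, Sakellaridis \cite{Sa} found formulas for spherical functions in which the $W$-translates of the colors play the role that $\Theta$ plays here. We are not aware of an earlier formula covering all reductive $H$ over $\C$.

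Our proof is modelled on Knop's work on multiplicity free representations \cite{Kn00}. From there we take the idea of studying difference operators on $W$-invariant polynomials, and of finding zeros of their coefficients from the boundary of the weight monoid. We also use an idea from Sato's theory of $b$-functions \cite{SSM}. The classification of spherical subgroups is not used, although Lemma~\ref{lem:one} uses the list of spherical roots.

As for Theorem~\ref{C}, the model is Viro's patchworking, in the form used by Mikhalkin \cite{Mi} for hypersurfaces of a torus. Jonsson \cite{Jo} proved Kuratowski convergence in tori in all codimensions. Delloque and Kaveh \cite{DK} identified the limit of the amoebae of a hypersurface in $\GL_n(\C)$. The use of Chow forms to follow torus degenerations goes back to \cite{KSZ}.

The paper is organized as follows. Section~\ref{sec:prelim} collects background. Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{sec:c}, and Theorem~\ref{C} in Section~\ref{sec:amoebae}. Section~\ref{sec:ex} contains examples.

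\section{Preliminaries on spherical varieties and satellites}\label{sec:prelim}

\subsection{Background on spherical geometry}
A general reference is \cite{Ti}. Fix a Borel subgroup $B$ and a Weyl group invariant scalar product on the real weight space of $G$. The \textbf{colors} of $X$ are its $B$-stable prime divisors. A color $D$ defines a linear form $\delta_D(\lambda)=\ord_Df_\lambda$ on $\Lambda$. These forms cut out the cone $C$, and $\Lambda^+=C\cap\Lambda$.

A \textbf{tail} is a weight $\lambda+\mu-\eta$ with $V_\eta\subset V_\lambda V_\mu$. Every tail is a sum of positive roots of $G$. The valuation cone $\V$ consists of the real linear forms on $\Lambda$ that are $\le0$ on all tails. Its rational points are the $G$-invariant $\mathbb{Q}$-valued valuations of $\C(X)$. Such a valuation $v$ equals $v(\lambda)$ on $V_\lambda\setminus\{0\}$, and its value on a regular function is the minimum of its values on the isotypic components.

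\begin{Th}[Knop \cite{Kn94a,Kn94b,Kn96}]\label{th:Knop}
\begin{enumerate}
\item Let $Q$ be the lattice generated by the tails. The primitive vectors of $Q$ on the extremal rays of the cone spanned by the tails form a basis $\Sigma$ of $Q$. They are the simple roots of a reduced root system $\Delta$, whose coroots $\beta^\vee=2(\beta,\cdot)/(\beta,\beta)$ are integral on $\Lambda$. Its Weyl group $W$ is the little Weyl group of $X$.
\item Let $X$ be affine. Then $W$ lifts to a subgroup of the Weyl group of $G$ that stabilizes $\rho_G+\Lambda_\C$. A $G$-invariant differential operator on $X$ acts on $V_\lambda$ by the value at $\rho_G+\lambda$ of a $W$-invariant polynomial on $\rho_G+\Lambda_\C$, and every such polynomial occurs.
\end{enumerate}
\end{Th}

In (2), the group $W$ fixes $\rho_G-\rho$, the point of $\rho_G+\Lambda_\R$ nearest to the origin. So the eigenvalues are exactly the functions $p(\lambda+\rho)$ with $p\in\C[\Lambda_\C]^W$, where $W$ acts linearly. Note also that
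\begin{equation}\label{eq:pos}
\beta^\vee(\lambda)\ge0\quad\text{and}\quad\beta^\vee(\rho)>0\qquad(\beta\in\Delta^+,\ \lambda\in\Lambda^+),
\end{equation}
since $\beta$ is a nonnegative combination of positive roots of $G$.

A simple root $\alpha$ of $G$ \textbf{moves} a color if the minimal parabolic subgroup $P_\alpha$ does not stabilize that color. For $\sigma\in\Sigma$, let $\supp\sigma$ be the set of simple roots of $G$ that occur in $\sigma$. The following facts are needed only in Lemma~\ref{lem:one}. See \cite{Lu} and \cite[\S30]{Ti}; part (3) is read off from the list of spherical roots and its compatibility conditions \cite[\S1.1]{BL}.

\begin{Th}\label{th:Luna}
\begin{enumerate}
\item Each simple root $\alpha$ of $G$ has one of four types.
\begin{itemize}
\item[$(p)$] It moves no color, and $\alpha^\vee|_\Lambda=0$.
\item[$(a)$] It moves two colors.
\item[$(2a)$] It moves one color $D$, we have $\alpha^\vee|_\Lambda=2\delta_D$, and $2\alpha$ is a primitive vector of $\Lambda$ proportional to an element of $\Sigma$.
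\item[$(b)$] It moves one color $D$, and $\alpha^\vee|_\Lambda=\delta_D$.
\end{itemize}
\item Two distinct simple roots that move a common color are either both of type $(a)$, or orthogonal and both of type $(b)$.
\item Let $\sigma\in\Sigma$. Suppose that $\alpha\in\supp\sigma$ is not of type $(p)$ and that $\alpha^\vee(\sigma)\le0$. Then, up to scaling $\sigma$, one of the following holds:
\begin{itemize}
\item the support has type $B_n$, $\sigma=\alpha_1+\dots+\alpha_n$ and $\alpha=\alpha_n$;
\item the support has type $C_n$, $\sigma=\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$ and $\alpha=\alpha_1$;
\item the support has type $G_2$, $\sigma=\alpha_1+\alpha_2$ and $\alpha=\alpha_1$.
\end{itemize}
\end{enumerate}
\end{Th}

\subsection{Curves and satellites}
The field $\K$ is algebraically closed, and we evaluate its elements at small $t>0$. The invariant valuation of $\gamma\in X(\K)$ is given by $v_\gamma(f)=\ord_tf(g\gamma)$ for general $g\in G$; see \cite[\S1.2]{BHHK}.

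Let $v\in\V$ be rational and nonzero. Then $v=a\ord_D$, where $a>0$ and $X\cup D$ is a smooth embedding of $X$ whose boundary $D$ is a single orbit of codimension one. The \textbf{satellite} $X_v$ is the normal bundle of $D$ with the zero section removed. It is a spherical homogeneous space with weight lattice $\Lambda$. This construction is due to Brion; see Batyrev and Moreau \cite[\S2]{BM}.

Every $f\in\C(X)^*$ has a leading term $f^v\in\C(X_v)^*$ along $D$, and $f^v$ is regular if $f$ is. The map $f\mapsto f^v$ is multiplicative, and it embeds each $V_\lambda$ equivariantly in $\C[X_v]$. If $\Phi_\lambda=\sum|f_i|^2$, we put $\Phi_\lambda^v=\sum|f_i^v|^2$. This function is positive because $X_v$ is homogeneous.

Suppose that $v_\gamma=v$. Choose an affine open set $U\subset X\cup D$ that meets $D$ and on which $D$ has an equation $z$. For general $g$, a finite set of generators of $\C[U]$ has nonnegative order on $g\gamma$, and $z$ has order $a$. So $g\gamma$, and hence $\gamma$, tends to a point of $D$ and has contact of order $a$ with $D$. The coefficient of $t^a$ in the normal direction is a point $\ini(\gamma)\in X_v$. Near the limit point, each $f\in\C[X]$ is the $\ord_D(f)$-th power of a local equation of $D$ times a regular function. Therefore
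\begin{equation}\label{eq:lead}
f(\gamma(t))=t^{v(f)}\big(f^v(\ini\gamma)+O(t^{\varepsilon})\big),
\end{equation}
where $1/\varepsilon$ is a common denominator of the exponents in $\gamma$. For $v=0$ the same holds with $X_0=X$, $f^0=f$ and $\ini\gamma=\gamma(0)$. Every point of $X_v$ has the form $\ini\gamma$, as one sees by reparametrizing a curve transversal to $D$.

\section{Spherical functions, difference operators, and the product formula}\label{sec:c}

\subsection{The leading coefficient along a curve}
The following is a more precise form of \cite[Lemma 2.5]{BHHK}.

\begin{Lem}\label{lem:prod}
We have $\Phi_\lambda\Phi_\mu=\Phi_{\lambda+\mu}+\sum_\eta q_\eta\Phi_\eta$ with $q_\eta\geq0$, where the sum is over the $\eta\ne\lambda+\mu$ such that $V_\eta\subset V_\lambda V_\mu$.
\end{Lem}

\begin{proof}
Let $m:V_\lambda\otimes V_\mu\to\C[X]$ be multiplication. Then $\Phi_\lambda\Phi_\mu=\sum|m(e_i)|^2$ for any orthonormal basis $e_i$. Take a basis adapted to an orthogonal decomposition into irreducible modules. By Schur's lemma, on each summand $m$ is zero or a multiple of an isometry onto some $V_\eta$. On the unique summand of highest weight $\lambda+\mu$ it is an isometry, since $m(f_\lambda\otimes f_\mu)=f_{\lambda+\mu}$.
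\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The first claim follows by applying \eqref{eq:lead} to an orthonormal basis of $V_\lambda$. If $v$ is interior, then $v(\eta)>v(\lambda+\mu)$ for each $\eta$ in Lemma~\ref{lem:prod}. Hence $\Phi_\lambda\Phi_\mu/\Phi_{\lambda+\mu}$ tends to $1$ along $\gamma$, which is the second claim. By the lemma this quotient is everywhere at least $1$, so its infimum is $1$. This is the third claim.
\end{proof}

\subsection{Difference operators}
For the rest of this section, $H$ and $K$ are as in Theorem~\ref{B}. By Lemma~\ref{lem:prod} we can write
\begin{equation}\label{eq:pieri}
\phi_\mu\phi_\lambda=\sum_\nu a^\mu_\nu(\lambda)\,\phi_{\lambda+\nu},\qquad\text{with}\quad a^\mu_\mu(\lambda)=\frac{c(\lambda)c(\mu)}{c(\lambda+\mu)}.
\end{equation}
We set $a^\mu_\nu(\lambda)=0$ if $\lambda+\nu\notin\Lambda^+$. The coefficients are nonnegative, and evaluation at $eH$ shows that their sum is $1$. If $a^\mu_\nu(\lambda)\ne0$, then $\mu-\nu$ is a tail, and $\nu$ is a weight of $V_\mu$ because $V_{\lambda+\nu}$ occurs in $V_\lambda\otimes V_\mu$. So $\nu$ lies in the finite $W$-stable set
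$$N_\mu=\{\nu\in\mu+Q:\ |\nu|\le|\mu|\}.$$

Let $e_\lambda\in V_\lambda^*$ be evaluation at $eH$. It is an $H$-fixed unit vector for the Hermitian product that defines $\phi_\lambda$. Put $\omega_\lambda(g)=\langle ge_\lambda,e_\lambda\rangle$. Since $K\cap H$ is Zariski dense in $H$, this function is $H$-biinvariant. As a function on $X$ it lies in $V_\lambda$ and equals $1$ at $eH$. We have $\phi_\lambda(gH)=\omega_\lambda(g^*g)$, where $g^*$ is the adjoint with respect to $K$. The elements $g^*g$ are Zariski dense in $G$, so the $\omega_\lambda$ also satisfy \eqref{eq:pieri}.

\begin{Prop}\label{prop:op}
Fix $\mu\in\Lambda^+$. For each $p\in\C[\Lambda_\C]^W$ there is $Lp\in\C[\Lambda_\C]^W$ such that
\begin{equation}\label{eq:L1}
(Lp)(\lambda+\rho)=\sum_{\nu\in N_\mu}a_\nu^\mu(\lambda)\,p(\lambda+\rho+\nu)\qquad\text{for all }\lambda\in\Lambda^+.
\end{equation}
There are unique rational functions $A^\mu_\nu$ on $\Lambda_\C$ such that, for all $p$,
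\begin{equation}\label{eq:L2}
(Lp)(\xi)=\sum_{\nu\in N_\mu}A^\mu_\nu(\xi)\,p(\xi+\nu).
\end{equation}
They satisfy $A^\mu_{w\nu}(w\xi)=A^\mu_\nu(\xi)$ for $w\in W$, and $A^\mu_\nu(\lambda+\rho)=a^\mu_\nu(\lambda)$ for all $\lambda\in\Lambda^+$ outside a hypersurface.
\end{Prop}

\begin{proof}
Let $\mathcal D$ be the invariant differential operator with eigenvalues $p(\lambda+\rho)$. The functional $f\mapsto\mathcal D(\omega_\mu f)(eH)$ is $H$-invariant and depends only on a finite jet of $f$ at $eH$. So it equals $f\mapsto(\mathcal D'f)(eH)$ for some invariant differential operator $\mathcal D'$. Let $Lp$ be the polynomial that gives the eigenvalues of $\mathcal D'$. Taking $f=\omega_\lambda$ yields \eqref{eq:L1}.

For general $\xi$ the points $\xi+\nu$ lie in distinct $W$-orbits. Hence there are invariants $p_i$ for which the square matrix $(p_i(\xi+\nu))$ has a determinant that is not identically zero. By Cramer's rule, $a^\mu_\nu(\lambda)$ agrees with a rational function of $\lambda+\rho$ outside a hypersurface. Then \eqref{eq:L2} follows because $\Lambda^+$ is Zariski dense. The same determinant gives uniqueness. Uniqueness and the invariance of $p$ and $Lp$ give the equivariance.
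\end{proof}

Our aim is to compute $F_\mu:=A^\mu_\mu$. Write $d(\lambda)=\dim V_\lambda$. Let $\lambda^*$ be the highest weight of $V_\lambda^*$, and let $w_0$ be the longest element of $W$.

\begin{Lem}\label{lem:dual}
The map $\lambda\mapsto\lambda^*$ preserves $\Lambda^+$ and coincides there with $-w_0$. We have $w_0\rho=-\rho$ and $\Theta=-\Theta$. As rational functions of $\xi=\lambda+\rho$,
\begin{equation}\label{eq:dim}
\frac{d(\lambda+\mu)}{d(\lambda)}=\frac{F_\mu(\xi)}{F_\mu(-\xi-\mu)}.
\end{equation}
\end{Lem}

\begin{proof}
The module $V_\lambda$ contains the $H$-fixed vector $\omega_\lambda$, so $\lambda^*\in\Lambda^+$, and $\omega_{\lambda^*}=\overline{\omega_\lambda}$ on $K$. The isometry $*$ fixes $\rho_G$ and preserves $\Lambda$, so $\rho^*=\rho$. Compute $\int_K\omega_\lambda\omega_\mu\overline{\omega_{\lambda+\mu}}$ and its complex conjugate by Schur orthogonality. This gives
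\begin{equation}\label{eq:adj}
a^\mu_\mu(\lambda)/d(\lambda+\mu)=a^{\mu^*}_{-\mu}(\lambda+\mu)/d(\lambda).
\end{equation}
Thus $A^{\mu^*}_{-\mu}\ne0$, and by equivariance $A^{\mu^*}_\nu\neq0$ for $\nu=-w_0\mu$. So $\mu^*-\nu$ is a tail. Since $\nu$ is dominant for $\Delta^+$, we get $|\mu^*|^2\ge|\nu|^2+|\mu^*-\nu|^2$. But $|\mu^*|=|\nu|$, so $\mu^*=\nu$. Consequently $-w_0$ fixes $\rho$ and permutes the facet normals, and so $\Theta=-\Theta$.

Complex conjugation on $K$ also gives $A^{\mu^*}_{\mu^*}(\xi^*)=F_\mu(\xi)$. Applying $w_0$, we obtain $A^{\mu^*}_{-\mu}(-\xi)=F_\mu(\xi)$. Now \eqref{eq:adj} becomes \eqref{eq:dim}.
\end{proof}

\subsection{Poles and zeros}
Put $P_\mu=F_\mu\prod_{\beta\in\Delta^+}(\beta^\vee)_{\beta^\vee(\mu)}$.

\begin{Lem}\label{lem:poles}
\begin{enumerate}
\item $P_\mu$ is a polynomial.
\item If $\delta$ is a facet normal, $\theta\in W\delta$ and $\theta(\mu)>0$, then $(\theta+\delta(\rho))_{\theta(\mu)}$ divides $P_\mu$.
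\item $F_\mu(\lambda+\rho)=a^\mu_\mu(\lambda)$ for every $\lambda\in\Lambda^+$.
\end{enumerate}
\end{Lem}

\begin{proof}
We use the following interpolation principle. At finitely many points in distinct $W$-orbits, one can prescribe the jets of an invariant polynomial to any order, provided that each jet is invariant under the stabilizer of its point. We write $\approx$ for agreement to high order. Limits are taken along a general line through the point in question. On such a line each $A^\mu_\nu$ has a pole of finite order at worst.

Let $\mathcal H\subset\Lambda_\C$ be an irreducible hypersurface and let $\xi_0$ be a general point of $\mathcal H$. There are two cases.

\emph{Case 1: $\xi_0+\mu$ is not $W$-conjugate to any $\xi_0+\nu$ with $\nu\in N_\mu\setminus\{\mu\}$.} Take $p\approx1$ at $\xi_0+\mu$ and $p\approx0$ at the other points $\xi_0+\nu$. By \eqref{eq:L2}, $F_\mu(\xi)\to(Lp)(\xi_0)$ as $\xi\to\xi_0$. So $F_\mu$ has no pole along $\mathcal H$.

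\emph{Case 2: $w(\xi+\mu)=\xi+\nu$ on $\mathcal H$, for some $w\in W$ and $\nu\in N_\mu\setminus\{\mu\}$.} Then $w-1$ has rank one, so $w=s_\beta$ with $\beta\in\Delta^+$. Thus $\nu=\mu-m\beta$, and $\mathcal H$ is the zero set of $y=\beta^\vee(\xi+\mu)-m$. Roots are primitive in $Q$, and $|\nu|\le|\mu|$. Hence $m$ is an integer with $1\le m\le\beta^\vee(\mu)$, and $y$ is one of the factors of $(\beta^\vee)_{\beta^\vee(\mu)}$. The hyperplane $\mathcal H$ determines $\beta$, $m$ and $\nu$. Since $m\ne0$, the point $\xi_0+\mu$ has trivial stabilizer.

Consider invariants with $p\approx0$ at $\xi_0+\nu'$ for all $\nu'\ne\mu,\nu$. Taking $p\approx1$ at $\xi_0+\mu$ shows that $F_\mu+A^\mu_\nu$ stays bounded. Now take $p\approx\beta^\vee-m$ at $\xi_0+\mu$. Then $p(\xi+\mu)\approx y$ and $p(\xi+\nu)\approx-y$, so $y(F_\mu-A^\mu_\nu)\to(Lp)(\xi_0)$. Hence $2yF_\mu\to(Lp)(\xi_0)$, and $yF_\mu$ has no pole along $\mathcal H$. This proves (1).

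In both cases, the last polynomial $p$ used vanishes at all the points $\xi_0+\nu'$ with $\nu'\ne\mu$. So $P_\mu$ vanishes on $\mathcal H$ as soon as the following holds for a Zariski dense set of $\xi_0\in\mathcal H$:
\begin{itemize}
\item[$(*)$] the functional $p\mapsto(Lp)(\xi_0)$ is a linear combination of the evaluations at the points $\xi_0+\nu'$ with $\nu'\in N_\mu\setminus\{\mu\}$.
\end{itemize}

For (2), replace $\delta$ by the facet normal $-\delta\circ w_0$, which has the same value at $\rho$. We may then write $\theta=-\delta\circ w$. Let $0\le j<\theta(\mu)$ be an integer, and let $\lambda\in\Lambda^+$ satisfy $\delta(\lambda)=j$. Then $\delta(\lambda+w\mu)<0$, so $a^\mu_{w\mu}(\lambda)=0$. By \eqref{eq:L1} and $W$-invariance, $(*)$ holds at $\xi_0=w^{-1}(\lambda+\rho)$. Because $\delta$ is a primitive facet normal and $\Lambda^+=C\cap\Lambda$, these points are Zariski dense in the hyperplane $\theta+\delta(\rho)+j=0$. This proves (2).

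For (3), let $\xi_0=\lambda+\rho$. By (1) and \eqref{eq:pos}, $F_\mu$ is regular at $\xi_0$. If $\nu\ne\mu$ contributes to \eqref{eq:L1} or \eqref{eq:L2}, then $\mu-\nu$ is a nonzero tail, and
$$|\xi_0+\mu|^2-|\xi_0+\nu|^2=2(\xi_0,\mu-\nu)+|\mu|^2-|\nu|^2>0 .$$
So we can take $p\approx1$ at $\xi_0+\mu$ and $p\approx0$ at all these points $\xi_0+\nu$. Both sides of (3) then equal $(Lp)(\xi_0)$.
\end{proof}

Write $\doteq$ for equality up to a nonzero factor independent of $\xi$. By \eqref{eq:pieri} and the identity $(y)_{m+n}=(y)_m(y+m)_n$, we have
\begin{equation}\label{eq:cocycle}
P_\mu(\xi)\,P_{\mu'}(\xi+\mu)\doteq P_{\mu+\mu'}(\xi)\doteq P_{\mu'}(\xi)\,P_\mu(\xi+\mu').
\end{equation}
The next lemma is a simple case of the Ore--Sato theorem \cite{SSM}.

\begin{Lem}\label{lem:sato}
There are a finite set $\Psi$ of primitive integral forms that are nonnegative on $C$, and positive integers $m_\theta$ for $\theta\in\Psi$, with the following property. Up to a scalar, each $P_\mu$ is a product of factors $\theta+\mathrm{const}$ with $\theta\in\Psi$, and exactly $m_\theta\theta(\mu)$ of them have linear part $\theta$. Moreover,
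\begin{equation}\label{eq:degree}
\sum_{\theta\in\Psi}m_\theta\,\theta=\sum_{\beta\in\Delta^+}\beta^\vee .
\end{equation}
\end{Lem}

\begin{proof}
Let $q$ be an irreducible factor of some $P_\mu$. Its stabilizer under translation by $\Lambda$ is a saturated proper sublattice. So the translates of $q$ are indexed by a nonzero free quotient $O$ of $\Lambda$. Let $n(\mu)$ be the number of irreducible factors of $P_\mu$ that are translates of $q$, counted with multiplicity. Add up the indices of such factors on the two ends of \eqref{eq:cocycle}. This gives
$$n(\mu')\,\bar\mu=n(\mu)\,\bar\mu'\qquad\text{in }O.$$
Since $n$ is not identically zero, the image of $\Lambda^+$ in $O$ lies on a ray. So $O\cong\Z$ by means of a primitive form $\theta$ that is nonnegative on $C$. Then $q$ is an irreducible polynomial in $\theta$, hence linear. Also $n$ is a multiple of $\theta$, and the multiple is an integer because $\theta(\Lambda^+)$ generates $\Z$. Every such orbit of factors occurs in $P_\mu$ when $\mu$ is interior to $C$, so there are finitely many. This proves the first claim.

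By Schur orthogonality, $1/c(\lambda)=\Phi_\lambda(eH)=d(\lambda)\int_K|f_\lambda(kH)|^2dk$. Let $\mu$ be interior to $C$. As $n\to\infty$,
$$F_\mu(n\mu+\rho)=c(\mu)\,\frac{d((n+1)\mu)}{d(n\mu)}\,\frac{\int_K|f_\mu(kH)|^{2n+2}dk}{\int_K|f_\mu(kH)|^{2n}dk}\ \longrightarrow\ c(\mu)\max_{k\in K}|f_\mu(kH)|^2 .$$
The limit is finite and nonzero, and all the forms $\theta$ and $\beta^\vee$ are positive at $\mu$. So $F_\mu$ has degree zero. This is \eqref{eq:degree} evaluated at $\mu$, and such $\mu$ span $\Lambda_\R$.
\end{proof}

We now show that Lemma~\ref{lem:poles} has found almost all the zeros.

\begin{Prop}\label{prop:count}
We have $\Theta=\Theta^+\sqcup-\Theta^+$ and $\Psi=\Theta^+$. The multiplicity $m_\theta$ is $2$ for $\theta\in\Theta_2^+$ and $1$ otherwise.
\end{Prop}

\begin{proof}
If $\theta\in\Theta$ is positive somewhere on $\Lambda^+$, then $\theta\in\Psi$ by Lemma~\ref{lem:poles}(2). As $\Theta=-\Theta$, we get $\Theta=\Theta^+\sqcup-\Theta^+$ and $\Theta^+\subset\Psi$.

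Next we show that $m_\theta\ge2$ for $\theta=\delta\circ w\in\Theta_2^+$. Let $\mu$ be interior to $C$. Let $F^{\rm top}_\mu$ be the top homogeneous part of $F_\mu$, which has degree zero. For general $\lambda\in\Lambda^+$,
$$F^{\rm top}_\mu(w^{-1}\lambda)=\lim_{n\to\infty}F_\mu\big(w^{-1}(n\lambda+\rho)\big)=\lim_{n\to\infty}a^\mu_{w\mu}(n\lambda)\in[0,1].$$
The cone $w^{-1}C$ has a facet on the hyperplane $\theta=0$, so $F^{\rm top}_\mu$ has no pole along this hyperplane. Its order there is $(m_\theta-2)\theta(\mu)$. Hence $m_\theta\ge2$.

For $\theta\in\Theta$, put $m^0_\theta=2$ if $2\theta$ is a coroot and $m^0_\theta=1$ otherwise. By what we have shown and \eqref{eq:degree}, the form
$$\psi=\sum_{\beta\in\Delta^+}\beta^\vee-\sum_{\theta\in\Theta^+}m_\theta^0\,\theta$$
is a nonnegative combination of elements of $\Psi$. It suffices to prove that $\psi=0$.

Let $\sigma\in\Sigma$, with reflection $s$. The first sum in $\psi$ takes the value $2$ at $\sigma$. Call $\theta\in\Theta^+$ \emph{flipped} if $s\theta\in-\Theta^+$. The elements of $\Theta^+$ that are not flipped are permuted by $s$, so together they contribute $0$ to the second sum at $\sigma$. A flipped $\theta$ has $\theta(\sigma)\ge1$, because $\theta-s\theta=\theta(\sigma)\sigma^\vee$ is positive in the interior of $C$.

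By \eqref{eq:pos} we have $sC\not\subset C$, so some facet normal $\delta$ is flipped. Then $-s\delta$ is flipped as well. If $-s\delta\ne\delta$, these two forms contribute at least $2$. If $-s\delta=\delta$, then $2\delta=\delta(\sigma)\sigma^\vee$, so either $\delta(\sigma)\ge2$ or $m^0_\delta=2$. In every case $\psi(\sigma)\le0$.

For $\lambda\in\Lambda^+$, the weight $\lambda+\lambda^*=\lambda-w_0\lambda$ is a nonnegative combination of $\Sigma$. Hence $\psi(\lambda)+\psi(\lambda^*)\le0$. Both terms are nonnegative, so $\psi=0$.
\end{proof}

Consider the $W$-orbit of an element of $\Theta_2^+$, and let $\delta$ be a facet normal in it. The form $\delta$ spans an extremal ray of the cone dual to $C$, and that cone contains all simple coroots. So $2\delta=\sigma^\vee$ for a simple root $\sigma\in\Sigma$. Since $\sigma^\vee$ is even on all roots, $\sigma$ is the unique short simple root of a component of type $B_n$, where we include $B_1=A_1$. In particular, $\delta$ is the only facet normal in its orbit, and $k_\theta$ is well defined on $\Theta_2^+$. For the other $\theta\in\Theta^+$ it is well defined by Lemma~\ref{lem:poles}(2), since $m_\theta=1$. We have proved that
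\begin{equation}\label{eq:almost}
P_\mu\doteq\prod_{\theta\in\Theta^+}(\theta+k_\theta)_{\theta(\mu)}\prod_{\theta\in\Theta_2^+}r_{\theta,\mu}(\theta),
\end{equation}
where $r_{\theta,\mu}$ is a monic polynomial of degree $\theta(\mu)$ in one variable.

\subsection{The remaining factors}

\begin{Lem}\label{lem:one}
If $\C[X]$ is factorial, then each $\theta\in\Theta_2^+$ takes the value $1$ somewhere on $\Lambda^+$.
\end{Lem}

\begin{proof}
Each color $D$ has an equation, whose weight we call $\varpi_D\in\Lambda^+$. We have $\delta_D(\varpi_D)=1$, and $\delta_D(\varpi_{D'})=0$ for $D'\ne D$. So the facet normals are the $\delta_D$. A simple root $\alpha$ of $G$ moves $D$ if and only if $\alpha^\vee(\varpi_D)>0$.

Let $\theta\in W\delta_D$, with $2\delta_D=\sigma^\vee$ as above. In type $B_n$, every positive coroot conjugate to $\sigma^\vee$ contains $\sigma^\vee$ with coefficient $1$. So $\theta(\varpi_D)=1$ will follow once we show that $\varpi_D$ is orthogonal to every $\sigma'\in\Sigma\setminus\{\sigma\}$. Suppose that it is not. Then some $\alpha\in\supp\sigma'$ moves $D$.

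Since $\sigma^\vee=2\delta_D$, the roots in $\supp\sigma$ move no color other than $D$, and at least one of them moves $D$. By Theorem~\ref{th:Luna}(2), $\alpha$ is therefore not of type $(a)$. If it were of type $(2a)$, we would have $\sigma^\vee(2\alpha)=4>0$. Then $\sigma$ would be proportional to $\alpha$, and hence equal to $\alpha$, which is not in $\Lambda$. So $\alpha$ is of type $(b)$. Thus
$$\alpha^\vee(\sigma)=1\qquad\text{and}\qquad\alpha^\vee(\sigma')=\tfrac12\sigma^\vee(\sigma')\le0 .$$

As $\sigma$ lies in the root lattice of $G$, there is $\alpha'\in\supp\sigma$ with $\alpha^\vee(\alpha')$ odd. This root is adjacent to $\alpha$. By Theorem~\ref{th:Luna}(2) it does not move $D$, so it has type $(p)$. It is then orthogonal to $\sigma'$ and adjacent to a root of $\supp\sigma'$, which forces $\alpha'\in\supp\sigma'$.

Now apply Theorem~\ref{th:Luna}(3) to $\sigma'$ and $\alpha$. In the first case $\alpha'=\alpha_{n-1}$, and $\alpha^\vee(\alpha')=-2$ is even. In the other two cases $\alpha'=\alpha_2$, which is not orthogonal to $\sigma'$. Each case gives a contradiction.
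\end{proof}

\begin{Prop}\label{prop:rest}
For all $\theta\in\Theta_2^+$ and $\mu\in\Lambda^+$ we have $r_{\theta,\mu}(y)=(y+k'_\theta)_{\theta(\mu)}$.
\end{Prop}

\begin{proof}
It is enough to prove this with some constant $k'$, independent of $\mu$, in place of $k'_\theta$. Indeed, put $y=\theta(\xi)$ and $n=\theta(\mu)>0$. Compare, on the two sides of \eqref{eq:dim}, the linear factors that are functions of $y$. By Weyl's dimension formula there is a polynomial $q$ of degree $n_\theta$ such that
$$\frac{q(y+n)}{q(y)}=\frac{y+n}{y}\cdot\frac{(y+k_\theta)_n\,(y+k')_n}{(y+1-k_\theta)_n\,(y+1-k')_n}.$$
The coefficients of $1/y$ at infinity give $n_\theta=1+(2k_\theta-1)+(2k'-1)$, that is, $k'=k'_\theta$.

Suppose first that $\C[X]$ is factorial. Choose $\mu'$ with $\theta(\mu')=1$ and write $r_{\theta,\mu'}(y)=y+k'$. By \eqref{eq:cocycle},
$$r_{\theta,\mu}(y)\,(y+\theta(\mu)+k')=(y+k')\,r_{\theta,\mu}(y+1).$$
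So the rational function $r_{\theta,\mu}(y)/(y+k')_{\theta(\mu)}$ is periodic, and hence equal to $1$.

In general, pass to a finite cover of $G$ so that $\C[G]$ is factorial. Let $H'$ be the derived group of $H^0$. Then $\tilde X=G/H'$ is an affine spherical homogeneous space of $G\times H^0/H'$, with stabilizer isomorphic to $H^0$, and it satisfies the hypothesis of Theorem~\ref{B}. Its coordinate ring is factorial because $H'$ is connected and semisimple. The spherical functions of $X$ pull back to spherical functions of $\tilde X$.

The maps $\tilde X\to G/H^0\to X$ are quotients by groups of equivariant automorphisms, and such quotients do not change the cone spanned by the tails. So $X$ and $\tilde X$ have the same group $W$. They also have the same $\rho$, since by Lemma~\ref{lem:dual} it is the projection of $\rho_G$ to the span of the tails. Hence $F_\mu$ is the restriction to $\Lambda_\C$ of the corresponding function for $\tilde X$. By the factorial case, that function is, up to a scalar, of the form
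$$\prod_i\big((\vartheta_i+\kappa_i)_{\vartheta_i(\mu)}\big)^{e_i},\qquad e_i=\pm1,$$
where the integral forms $\vartheta_i$ are nonnegative on $C$. The family of triples $(\pm\vartheta_i,\kappa_i,e_i)$ is $W$-stable. Here we use that the numbers $n_\theta$ are constant on $W$-orbits, by Theorem~\ref{th:Knop}(2).

For $\theta\in\Theta^+$, collect the indices $i$ with $\vartheta_i|_\Lambda=l_i\theta$ and $l_i>0$. We find that the factors of $F_\mu$ that are functions of $\theta$ multiply to
$$\prod_{0\le j<\theta(\mu)}g_\theta(\theta+j),\qquad\text{where}\quad g_\theta(y)=\prod_i\big((l_iy+\kappa_i)_{l_i}\big)^{e_i}.$$
The function $g_\theta$ depends only on the $W$-orbit of $\theta$. If $\theta\in\Theta_2^+$, let $\delta$ be the facet normal in this orbit and choose $\mu\in\Lambda^+$ with $\delta(\mu)=1$. Then \eqref{eq:almost} gives $g_\theta=g_\delta\doteq(y+k_\theta)(y+k')/(2y)_2$ for some $k'$, as required.
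\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Equation \eqref{eq:almost} and Proposition~\ref{prop:rest} determine $F_\mu$ up to a scalar. By Lemma~\ref{lem:poles}(3) we have $F_\mu(\rho)=1$. So the right side $c_0(\mu)$ of \eqref{eq:main} is finite and nonzero, and it is that scalar. It follows that
$$\frac{c(\lambda)c(\mu)}{c(\lambda+\mu)}=F_\mu(\lambda+\rho)=\frac{c_0(\lambda)c_0(\mu)}{c_0(\lambda+\mu)}\qquad(\lambda,\mu\in\Lambda^+).$$
Thus $c/c_0$ extends to a homomorphism $\Lambda\to\R^*$. The sign of $c_0$ is constant on a translate of $\Lambda^+$ lying deep inside $C$, so this homomorphism is positive. We remove it by rescaling the $f_\lambda$.
\end{proof}

\section{Spherical amoebae and initial degenerations}\label{sec:amoebae}

In this section $X$ is again any quasi-affine spherical homogeneous space. Put $\tau=|\log t|$, $E_i=V_{\lambda_i}^*$ and $E^\circ=\prod_i(E_i\setminus\{0\})$. Evaluation of functions, and of their leading terms, defines equivariant maps $\iota:X\to E^\circ$ and $\iota_v:X_v\to E^\circ$. Let $\Log:E^\circ\to\R^s$ be the proper map $z\mapsto(-\log\|z_i\|)_i$. Then $\sLog_{\Gamma,t}=\frac2\tau\Log\circ\,\iota$, and likewise on $X_v$. The torus $(\C^*)^s$ acts on $E^\circ$ by scaling the factors. By \eqref{eq:lead},
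\begin{equation}\label{eq:iota}
\ord_t\iota(\gamma)=v\quad\text{and}\quad\lim_{t\to0}t^{-v}\iota(\gamma(t))=\iota_v(\ini\gamma),\qquad\text{where }v=v_\gamma\in\R^s.
\end{equation}

\subsection{Chow forms}
Embed $\PP=\prod_i\PP(\C\oplus E_i)$ in $\PP(M)$, where $M=\bigotimes_i\operatorname{Sym}^2(\C\oplus E_i)$. Let $M_0=\bigotimes_iE_i$ be the weight space of weight $(1,\dots,1)$. A point of $\PP$ lies in $E^\circ$ exactly when its $M_0$-component is nonzero.

An effective $k$-cycle in $\PP$ has a Chow form $R(\ell_0,\dots,\ell_k)$. This is a nonzero polynomial in $k+1$ linear forms on $M$, which vanishes exactly when the forms have a common zero on the support of the cycle. The Chow forms of a given degree, taken up to scalars, form a projective variety \cite[Chapter 4]{GKZ}. Let $Z(R)$ be the intersection of the support with $E^\circ$.

\begin{Lem}\label{lem:chow}
\begin{enumerate}
\item If complex Chow forms $R_n$ converge to $\bar R\ne0$, then $\dist(0,\Log Z(R_n))$ converges to $\dist(0,\Log Z(\bar R))$ in $[0,\infty]$.
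\item If a Chow form $R$ over $\K$ has a limit $\bar R\ne0$ at $t=0$, then $Z(\bar R)$ is the set of limits of the points $z\in Z(R)$ with $\ord_tz=0$.
\item $Z(R)\ne\emptyset$ if and only if $R$ involves the variables $\ell_j|_{M_0}$.
\end{enumerate}
\end{Lem}

\begin{proof}
A point $x$ lies on the support if and only if $R$ vanishes on all tuples of forms that vanish at $x$. This is a closed algebraic condition on $(x,R)$, so it passes to the limit.

Conversely, let $x$ lie on the support of $\bar R$. Choose $\ell_1,\dots,\ell_k$ that vanish at $x$ and cut this support in a finite set. Then $\bar R(\ell,\ell_1,\dots,\ell_k)$ is a nonzero product of factors $\ell(x_j)$, where the $x_j$ are the points of that set. The approximating Chow forms factor in the same way. By unique factorization, $x$ is a limit of points on their supports. This proves (2). It also proves (1), because $\Log$ is continuous and proper.

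If the $M_0$-component vanishes on the support, then $R$ does not depend on the $\ell_j|_{M_0}$. If it is nonzero at a point $x$ of the support, then any tuple can be made to vanish at $x$ by changing only the $\ell_j|_{M_0}$. As $R\ne0$, it must involve these variables. This proves (3).
\end{proof}

\begin{Lem}
The maps $\iota$ and $\iota_v$ are closed embeddings.
\end{Lem}

\begin{proof}
The subalgebra generated by the $V_{\lambda_i}$ is $G$-stable and contains all the $f_\lambda$, so it is $\C[X]$. Thus $\iota$ identifies $X$ with an open subset of its closure in $\prod E_i$. The ideal of the boundary is nonzero and $G$-stable, so it contains a monomial in the $f_{\lambda_i}$. Hence some $f_{\lambda_i}$, and with it $V_{\lambda_i}$, vanishes on each boundary orbit. So the boundary misses $E^\circ$.

In the same way, the leading terms of the $V_{\lambda_i}$ generate the algebra spanned by the leading terms of all regular functions. Its fraction field is $\C(X_v)$. So $\iota_v$ is birational onto its image, and by homogeneity it is an isomorphism onto its image. By \eqref{eq:iota}, this image is the set of limits in $E^\circ$ of points of $t^{-v}\iota(X_\K)$. That set is closed by Lemma~\ref{lem:chow}(2).
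\end{proof}

\subsection{Proof of Theorem~\ref{C}}
Identify $Y$ with $\iota(Y)$, and let $R$ be the Chow form of its closure in $\PP$. The equations used in the proof of Lemma~\ref{lem:chow} cut out $Y$ in $E^\circ$. By the Nullstellensatz, $Y_t=Z(R(t))$ for small $t$.

Decompose $R=\sum_\chi R_\chi$ into nonzero weight components, so that the translate of the cycle by $a\in(\C^*)^s$ has Chow form $\sum a^\chi R_\chi$. Write $R_\chi=t^{b_\chi}(\bar R_\chi+o(1))$ with $\bar R_\chi\ne0$. For $w\in\R^s$ put
$$g_\chi(w)=\max_{\chi'}\big(\langle\chi',w\rangle-b_{\chi'}\big)-\big(\langle\chi,w\rangle-b_\chi\big),\qquad S(w)=\{\chi:g_\chi(w)=0\},\qquad I_w=Z\Big(\sum_{\chi\in S(w)}\bar R_\chi\Big).$$
There are only finitely many different sets $I_w$. Up to a scalar, the Chow form of $t^{-w}Y_t$ is
\begin{equation}\label{eq:shift}
\sum_\chi t^{g_\chi(w)}\big(\bar R_\chi+o(1)\big),
\end{equation}
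where the terms $o(1)$ do not depend on $w$. For rational $w$, Lemma~\ref{lem:chow}(2) and \eqref{eq:iota} show that $I_w=\iota_w(\ini_wY)$ if $w\in\V$, and that $I_w=\emptyset$ otherwise. In particular, $\ini_wY$ is closed.

Call $\chi$ \emph{inner} if $\bar R_\chi$ involves the variables $\ell_j|_{M_0}$. By Lemma~\ref{lem:chow}(3),
$$T:=\strop(Y)=\{w:\ S(w)\text{ contains an inner weight}\}.$$
Let $T_w$ be the tropicalization of $I_w$. The same argument, applied to the constant family $I_w$, shows that $T_w$ is the union over the inner $\chi\in S(w)$ of the cones $\{g^w_\chi=0\}$, where $g_\chi^w(u)=\max_{\chi'\in S(w)}\langle\chi'-\chi,u\rangle$.

\smallskip
\emph{Step 1: if $I_w\ne\emptyset$, then $h_w:=d_H(\Log I_w,T_w)$ is finite.}
Take any sequence $u_n\in\R^s$. Pass to a subsequence on which each $g^w_\chi(u_n)$ converges in $[0,\infty]$. The translate $e^{u_n}I_w$ has amoeba $\Log I_w-u_n$ and Chow form $\sum_{\chi\in S(w)}e^{-g^w_\chi(u_n)}\bar R_\chi$. By Lemma~\ref{lem:chow}(1) and (3), $\dist(u_n,\Log I_w)$ is bounded if and only if $g^w_\chi(u_n)$ is bounded for some inner $\chi$.

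By Hoffman's error bound for linear inequalities \cite{Ho}, $g^w_\chi$ lies between two positive multiples of the distance to the cone $\{g^w_\chi=0\}$. So the last condition holds if and only if $\dist(u_n,T_w)$ is bounded. Applying this to sequences in $\Log I_w$ and in $T_w$ proves the claim.

\smallskip
\emph{Step 2: local comparison.}
Let $w$ be rational, and let $t_n\to0$ and $\tau_n=|\log t_n|$. Let $u_n=\tau_nw_n$ be points such that $\liminf g_\chi(w_n)>0$ for all $\chi\notin S(w)$. We claim that, after passing to a subsequence:
\begin{itemize}
\item[(i)] $\dist(u_n,\Log Y_{t_n})$ and $\dist(u_n,\tau_nw+\Log I_w)$ have the same limit in $[0,\infty]$;
\item[(ii)] the sets $\tau_nT$ and $\tau_nw+T_w$ agree in a ball about $u_n$ whose radius tends to infinity.
\end{itemize}

On $S(w)$, the difference $\langle\chi,w\rangle-b_\chi$ is constant. So $t_n^{w-w_n}I_w$ has Chow form $\sum_{\chi\in S(w)}t_n^{g_\chi(w_n)}\bar R_\chi$. By \eqref{eq:shift}, this differs by $o(1)$ from the Chow form of $t_n^{-w_n}Y_{t_n}$. The largest of the coefficients $t_n^{g_\chi(w_n)}$ is $1$. So along a subsequence the two Chow forms have a common nonzero limit, and Lemma~\ref{lem:chow}(1) gives (i).

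For large $n$, on a ball of fixed radius about $w_n$, the maximum in the definition of $g_\chi$ is attained only at elements of $S(w)$. The descriptions of $T$ and $T_w$ then give (ii).

Taking $u_n=\tau_nw+u$ with $u$ fixed, we obtain
\begin{equation}\label{eq:pointwise}
\dist(u,\Log Y_t-\tau w)\to\dist(u,\Log I_w),\qquad\dist(u,\tau T-\tau w)\to\dist(u,T_w).
\end{equation}
In $\R^s$, pointwise convergence of distance functions is Kuratowski convergence. This proves part (1).

\smallskip
\emph{Step 3: a finite cover.}
For each nonempty set $S$ of weights, the function $\max_{\chi\in S}g_\chi$ is nonnegative, convex and piecewise linear. It attains its minimum at a rational point $w_S$. Choose a rational $\eta>0$ such that $2\eta$ is smaller than all the nonzero minima. For each $S$ with minimum zero put
$$U_S=\{w':\ g_\chi(w')>\eta\text{ for all }\chi\notin S(w_S)\}.$$
Given $w'\in\R^s$, the set $S=\{\chi:g_\chi(w')\le2\eta\}$ has minimum zero, so $S\subset S(w_S)$. Hence $U_S$ contains a ball about $w'$ whose radius does not depend on $w'$. Step 2 applies, with $w=w_S$, to any sequence $u_n\in\tau_nU_S$. Put
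$$\mathcal P_t=\bigcup_S\ \tau U_S\cap(\tau w_S+\Log I_{w_S}).$$
By (i), along any sequence of points of $\mathcal P_{t_n}$ the distance to $\Log Y_{t_n}$ tends to $0$. By (i) and the uniform radius, the same is true with the two sets exchanged. Therefore
\begin{equation}\label{eq:lim1}
d_H(\Log Y_t,\mathcal P_t)\to0 .
\end{equation}

Let $h$ be the largest of the numbers $h_w$. Take points $u_n\in\Log Y_{t_n}$ lying in $\tau_nU_S$ for one $S$, and let $w=w_S$. By (i) and Step 1, they are within $h+o(1)$ of $\tau_nw+T_w$. By (ii), they are within $h+o(1)$ of $\tau_nT$. Reading this argument backwards treats points $u_n\in\tau_nT$. So $\limsup d_H(\Log Y_t,\tau T)\le h$. On the other hand, the Hausdorff distance of two sets is the supremum of the absolute difference of their distance functions. So \eqref{eq:pointwise} gives the opposite inequality for the lower limit, and
\begin{equation}\label{eq:lim2}
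d_H(\Log Y_t,\tau T)\to h .
\end{equation}

\smallskip
\emph{Step 4: the error term.}
Apply the exponential function in each coordinate. The families $\mathcal P_t$ and $\tau T$ become semialgebraic, since all the polyhedra involved are rational. For small $t$, the family $\Log Y_t$ becomes globally subanalytic. The exponential of the maximum norm distance becomes a semialgebraic function. So the exponentials of the left sides of \eqref{eq:lim1} and \eqref{eq:lim2} are globally subanalytic functions of $t$. Such a function has a Puiseux expansion at $0$ \cite{vdD}. Hence both limits are approached with an error $O(t^\varepsilon)$.

Now multiply by $2/\tau$ and discard the $S$ with $I_{w_S}=\emptyset$. Since each $T_w$ is a cone, we have $2h=h(Y)$. This proves parts (2) and (3). \qed

\section{Examples}\label{sec:ex}

The first three examples are those of \cite[\S4]{BHHK}.

\subsection{The group case}
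Let $X=G_1$ be a simply connected semisimple group, with the action of $G_1\times G_1$. Then $\Delta$ is the root system of $G_1$, the set $\Theta$ consists of the coroots, and $k_\theta=1$. So $c(\lambda)=\prod_{\beta>0}\beta^\vee(\rho)/\beta^\vee(\lambda+\rho)$. This is the reciprocal of Weyl's dimension formula for $G_1$, in agreement with the fact that $\phi_\lambda(g)$ is a normalized character evaluated at $g^*g$.

\subsection{The space $\SL_n(\C)/\SL_{n-1}(\C)$}
Let $n\ge3$, and let $p,q$ be the coordinates of $\lambda$ with respect to the first and last fundamental weights. The positive coroot is $p+q$, and $\Theta^+=\{p,q\}$. Both coordinates of $\rho$ equal $(n-1)/2$. Hence
$$c(p,q)=\frac{(n-1)_{p+q}}{(n-1)_p\,(n-1)_q}.$$
Theorem~\ref{A} now says that the infimum of $\phi_{(1,0)}\phi_{(0,1)}/\phi_{(1,1)}$ is $(n-1)/n$. This agrees with Timashev's computation in \cite[Example 2.10]{BHHK}, which after normalization reads $\phi_{(1,0)}\phi_{(0,1)}=\frac{n-1}n\phi_{(1,1)}+\frac1n$.

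\subsection{The space of hyperbolic triangles}
Let $X=\SL_2(\C)^3/\SL_2(\C)$, and let $p,q,r$ be the coordinates with respect to the three generators of $\Lambda^+$. The positive coroots are $p+q$, $p+r$ and $q+r$, and $\rho=(\frac12,\frac12,\frac12)$. The reflection for $p+q$ sends $(p,q,r)$ to $(-q,-p,p+q+r)$. So $\Theta^+=\{p,q,r,p+q+r\}$, all $k_\theta$ equal $\frac12$, and
$$c(p,q,r)=\frac{(p+q)!\,(p+r)!\,(q+r)!}{p!\,q!\,r!\,(p+q+r+1)!}.$$
This recovers the classical normalizing factor of the invariant trilinear forms of $\SL_2$. The factor $(p+q+r+1)!$ comes from a form that is not itself a facet normal.

\subsection{An example with $\Theta_2^+\neq\emptyset$}
For $X=F_4/\operatorname{Spin}_9$ we have $\Lambda=\Z$, $\Delta^+=\{1\}$ and $\rho=11/2$. The only facet normal $\theta$ lies in $\Theta_2^+$, and $n_\theta=15$. Thus $c(p)=(11)_{2p}/((11)_p(8)_p)$. Up to a factor $2^{-p}$, this is the leading coefficient of the Jacobi polynomial with parameters $(7,3)$, normalized at $1$, as expected.

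\subsection{A non-reductive stabilizer}\label{sec:nonred}
Identify a maximal unipotent subgroup of $\SL_2(\C)^3$ with $\C^3$, and let $U_0$ be the plane $u_1+u_2+u_3=0$. Consider the quasi-affine variety $X=\SL_2(\C)^3/U_0$. The group $G=\SL_2(\C)^3\times\C^*$ acts on it, with $\C^*$ acting on the right through the diagonally embedded torus.

For $m\in\Z_{\ge0}^3$, realize the irreducible representation of highest weight $m$ on the polynomials of degree at most $m_i$ in $y_i$, with the unipotent group acting by translations. The monomials are orthogonal, and $\|y_1^{j_1}y_2^{j_2}y_3^{j_3}\|^2=\prod_i\binom{m_i}{j_i}^{-1}$. The $U_0$-invariants have the basis $(y_1+y_2+y_3)^j$ for $0\le j\le\min m_i$, and these vectors have distinct $\C^*$-weights. So $\C[X]$ is multiplicity free. Hence $X$ is spherical, and $\Lambda^+$ is the set of these pairs $(m,j)$. We may take $\Phi_{(m,j)}(gU_0)=\|g\cdot(y_1+y_2+y_3)^j\|^2$.

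By the Iwasawa decomposition, any base point is a $K$-translate of some $gU_0$ with $g$ in the Borel subgroup containing $\C^3$. Such a $g$ sends $(y_1+y_2+y_3)^j$ to $(b+\sum a_iy_i)^j$ times a scalar that depends only on $m$. Here $b$ and the $a_i$ depend only on $g$, and all the $a_i$ are nonzero. Therefore
$$\frac{c(m,0)}{c(m,1)}=|b|^2+\frac{|a_1|^2}{m_1}+\frac{|a_2|^2}{m_2}+\frac{|a_3|^2}{m_3}\qquad(m_i\geq1).$$
The numerator of this rational function is linear in $m_1$ with coprime coefficients. So it is irreducible, and its degree is at least two. If $c$ were a homomorphism times a quotient of products of symbols $(\kappa)_{\theta(\lambda)}$ with $\theta$ linear, this ratio would be a quotient of products of linear functions of $m$. Thus no formula of the shape \eqref{eq:main} holds for this $X$, whichever base point is chosen.

\end{document}
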